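\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Clusters, train tracks and the number of fully irreducible automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N_k(R)$ be the number of conjugacy classes of fully irreducible
elements of $Out(F_k)$ with stretch factor at most $R$. By sorting graph
maps into ``clusters'' with equal edge frequencies, we prove for every
$k\ge 3$ that
$$
\log N_k(R)=R^{k-2}\,W(R^{k-1/2})+O(R^{k-5/2}\log R),
$$
where $W$ is the Lambert function. This closes the gap between the double
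exponential bounds of Kapovich and Pfaff. It also shows that almost all of
the corresponding closed geodesics in the moduli space of graphs avoid any
given compact set.
\end{abstract}

\section{Introduction}

The \emph{counting problem} for a free group $F$ of rank $k$ asks how many
conjugacy classes of fully irreducible elements of $Out(F)$ have stretch
factor at most $R$. An element $\phi\in Out(F)$ is \emph{fully
irreducible} if no positive power of $\phi$ fixes the conjugacy class of a
nontrivial proper free factor. Its \emph{stretch factor} $\lambda(\phi)>1$
is the largest exponential rate at which cyclic words grow under iteration
of $\phi$. Such an element translates an axis in Outer space by
$\log\lambda(\phi)$ in the Lipschitz metric. So this is a problem about
closed geodesics in the moduli space of graphs. We write $N_k(R)$ for the
number of classes in question.

For the mapping class group of a closed surface of genus $g$ the answer is
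due to Eskin and Mirzakhani~\cite{EM}. There are asymptotically
$R^{6g-6}/((6g-6)\log R)$ pseudo-Anosov classes with stretch factor at
most $R$, and most of the associated geodesics meet a fixed compact set.
Kapovich and Pfaff~\cite{KP} discovered that free groups behave very
differently. For $k\ge3$ they found constants $a,b,c>1$, depending on $k$,
such that
$$
c^{e^L}\le N_k(e^L)\le a^{b^L}
$$
for all large $L$. These bounds differ even after taking two logarithms,
and they leave open the problem of finding the true double exponential
rate. To our knowledge no sharper estimate has appeared since.

We solve this problem with a grouping that resembles one in Kapovich's work~\cite{Ka} on
Whitehead's algorithm. The lengths that matter there are linear functions
of finitely many subword frequencies. Hence long words fall into
``clusters'' with common behavior, and a single word with the right
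frequencies, obtained from an Euler circuit, can stand in for a whole
cluster. We borrow the term, and group by edge frequencies the words that define an automorphism, namely
the images of edges under a graph map. Only polynomially many clusters of
maps turn out to be relevant, so the task is to find the largest one.

\begin{conv}
Throughout, $F$ is free of rank $k\ge3$ and $R$ is sufficiently large in
terms of $k$. Constants in $O(\cdot)$ depend only on $k$. We define
$h=h(R)>0$ by
$$
he^h=R^{k-1/2}.
$$
Thus $h=W(R^{k-1/2})$, where $W$ is the Lambert function, and
$h\sim(k-\frac12)\log R$.
\end{conv}

We prove the following.

\begin{theor}\label{A}
Let $k\ge 3$. Then:
\begin{enumerate}
\item As $R\to\infty$,
$$
\log N_k(R)=hR^{k-2}+O(R^{k-5/2}\log R).
$$
\item Some number $\lambda\le R$ is the stretch factor of at least
$$
\exp\big(hR^{k-2}-O(R^{k-3}\log R)\big)
$$
conjugacy classes of fully irreducible elements of $Out(F)$.
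\end{enumerate}
\end{theor}

Informally, the largest cluster looks like this. The graph contains a
barbell whose bar has length $1$ and whose loops have lengths about
$2R^{-k}$ and $2R^{1-k}$. Reduced paths in this barbell have exponential
growth rate about $h$. The image of one edge spends length $R^{k-2}$ in
the barbell, and all ways of doing so give essentially different
automorphisms. The upper bound says that full irreducibility permits
neither a longer path nor shorter loops.

Expanding $h$ gives the rate sought in~\cite{KP}, together with lower
order terms.

\begin{corol}\label{B}
As $L\to\infty$,
$$
\log N_k(e^L)=e^{(k-2)L}\Big((k-\tfrac12)L-\log L-\log(k-\tfrac12)+o(1)\Big).
$$
In particular $\frac1L\log\log N_k(e^L)$ converges, and its limit is $k-2$.
\end{corol}

The next statement is the opposite of what happens for surfaces. Call
$\phi$ \emph{$(R,\delta)$-thick} if it is represented by an $R$-Lipschitz
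self-map of a metric graph of volume $1$ with no circle shorter than
$\delta$. This holds whenever $\lambda(\phi)\le R$ and some axis of $\phi$
meets the $\delta$-thick part of Outer space.

\begin{corol}\label{C}
Fix $0<\delta\le1$. Among the classes counted by $N_k(R)$, the proportion
that are $(R,\delta R^{3-k})$-thick tends to $0$ as $R\to\infty$. In
particular so does the proportion that are $(R,\delta)$-thick.
\end{corol}

Several other ingredients have precedents. Kapovich and Pfaff~\cite{KP}
also produce many classes by inserting a long word into a train track map.
They distinguish the results by means of lone axes, which we replace by
Proposition~\ref{few}. The principle that a gap between length scales
forces an invariant subgraph appears in~\cite{Be}. In
Proposition~\ref{factor} we look at a moment when two minima coincide, a
device familiar from the parametric geometry of numbers~\cite{SS}. Our
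homological test for full irreducibility is in the spirit of~\cite{GS}.

\section{Train tracks and clusters}

For background on train tracks and fold lines see~\cite{BH,BFH,HM}.

\begin{conv}
The symbols $\Gamma,\Gamma'$ denote finite connected graphs of rank $k$
with all valences at least $3$. They have at most $2k-2$ vertices and at
most $3k-3$ edges. We fix one graph of each isomorphism type. A
\emph{metric graph} $G$ is such a graph together with positive edge
lengths $\ell$, and $\vol$ denotes total length. A \emph{marking}
identifies the fundamental group with $F$, up to conjugation.

The reverse of an edge $e$ is $\bar e$. An edge path is \emph{reduced} if
it has no subpath $e\bar e$. A \emph{subgraph} is a union of closed edges,
and it is a \emph{core} subgraph if it has no vertex of valence one. A
\emph{circle} is an embedded circle.
\end{conv}

\begin{defn}[Clusters]
A map $g:\Gamma\to\Gamma'$ is \emph{tight} if it sends vertices to
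vertices and edges to reduced, possibly trivial, edge paths. We identify
$g$ with this list of paths. Its \emph{frequency matrix} $M(g)$ records
how many times $g(e)$ crosses $e'$, in either direction, for all edges $e$
of $\Gamma$ and $e'$ of $\Gamma'$. A \emph{cluster} is the set of all
tight maps with a given domain, target and frequency matrix. For a metric
$\ell$ on $\Gamma'$ put $\ell(g)=\sum_e\ell(g(e))$.
\end{defn}

\begin{lem}\label{basic}
The following hold:
\begin{enumerate}
\item For each metric $\ell$ on $\Gamma'$ and each edge $e$ of $\Gamma$,
the number $\ell(g(e))$ is constant on clusters.
\item A $C$-Lipschitz map $G\to G'$ is homotopic to a tight map $g$ with
$\ell(g)\le C\vol(G)+3k\vol(G')$.
\item Suppose that a reduced path of length at most $D$ has no subpath
going once around a circle shorter than $\delta$. Then it has at most
$(2k-2)(D/\delta+1)$ edges.
\end{enumerate}
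\end{lem}

\begin{proof}
For (1), note that $\ell(g(e))$ is linear in $M(g)$. For (2), move the
image of each vertex to a nearest vertex, a distance of at most
$\vol(G')/2$, and tighten. For (3), any $2k-2$ consecutive edges visit
some vertex twice, and a shortest closed subpath goes once around a
circle.
\end{proof}

\begin{defn}[Train track maps]
A \emph{train track map} is a tight homotopy equivalence
$f:\Gamma\to\Gamma$ such that $M(f)$ is irreducible and all paths
$f^j(e)$, $j\ge1$, are nontrivial and reduced. If $\lambda$ is the
Perron--Frobenius eigenvalue of $M(f)$, an \emph{eigenmetric} is a metric
with $\ell(f(e))=\lambda\ell(e)$ for all $e$.

A \emph{direction} at a vertex $v$ is an oriented edge starting at $v$,
and a \emph{turn} is an unordered pair of directions at one vertex. The
path $ee'$ crosses the turn $\{\bar e,e'\}$. The \emph{Whitehead graph} of
$f$ at $v$ has the directions at $v$ as vertices, and has as edges the
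turns at $v$ crossed by some $f^j(e)$.
\end{defn}

Bestvina and Handel~\cite{BH} proved that every fully irreducible $\phi$
is represented by a train track map. For any such representative
$\lambda=\lambda(\phi)$. If $f(e)$ crosses $e'$ then
$\ell(e')\le\lambda\ell(e)$ in an eigenmetric. So irreducibility of $M(f)$
gives
\begin{equation}\label{ratio}
\ell(e')\le\lambda^{3k}\ell(e)\quad\text{for all edges }e,e'.
\end{equation}

We also need the attracting lamination and the attracting tree, in the
following standard form~\cite{BFH,GJLL}; see also~\cite{HM}.

\begin{prop}\label{tree}
Let $\phi$ be fully irreducible. There are an $\mathbb R$-tree $T$ with an
isometric $F$-action and an $F$-invariant set of pairs of distinct points
of $\partial F$, called \emph{leaves}, with the following properties. Let
$f:G\to G$ be any train track map on a marked graph representing $\phi$,
and realize leaves as geodesic lines in the universal cover $\widetilde G$.
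\begin{enumerate}
\item The finite edge paths in leaves are exactly the lifts of subpaths of
the paths $f^j(e)$.
\item For a suitably scaled eigenmetric there is an equivariant map
$\pi:\widetilde G\to T$ that is isometric on each leaf. The line in $T$
onto which a leaf maps does not depend on $G$.
\item By changing the marking by powers of $\phi$, one can multiply the
metric in \textup{(2)} by any integer power of $\lambda(\phi)$.
\item For all $y,z\in\widetilde G$ the set $\pi([y,z])$ lies within
distance $\vol(G)$ of $[\pi(y),\pi(z)]$.
\end{enumerate}
\end{prop}

\section{The volume functional}

Here we show how full irreducibility limits the shape of a metric graph.

\begin{defn}[Admissible graphs and volumes]
A metric graph is \emph{admissible} if it has an $R$-Lipschitz self-map
representing a fully irreducible element. This property is invariant under
scaling.

For a marked metric graph $G$ and a free factor $A$ of rank two, let
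$\vol_G(A)$ be the volume of the core of the cover of $G$ corresponding to
$A$. Let $s(G)$ be the least volume of a connected subgraph of $G$ of rank
at least two.
\end{defn}

The core of the $A$-cover immerses onto a connected core subgraph $H_A$ of
$G$. This subgraph has rank at least two and volume at most $\vol_G(A)$.
Conversely, a subgraph realizing $s(G)$ is a core subgraph of rank two,
and it represents a free factor. Hence $s(G)=\min_A\vol_G(A)$.

If there is a $1$-Lipschitz map $G\to G'$ respecting markings, then
$\vol_{G'}(A)\le\vol_G(A)$. Indeed, after lifting to the $A$-covers, the
image of the first core contains the second.

\begin{lem}\label{two}
Let $G$ be admissible and let $A,B$ be non-conjugate free factors of rank
two. Then
$$
\vol(G)\le(1+R)^{k-3}\big(\vol_G(A)+\vol_G(B)\big).
$$
\end{lem}

\begin{proof}
Call a nonempty core subgraph \emph{large} if all its components have rank
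at least two. If $H\subsetneq H'$ are large then $-\chi(H)<-\chi(H')$.
This follows from $-\chi=\frac12\sum_v(\mathrm{val}(v)-2)$, since $H'$ has
either a new edge at a vertex of $H$ or a new component.

Let $f$ be a map witnessing admissibility, and let $H\ne G$ be large. The
core $H'$ of $H\cup f(H)$ is a large subgraph containing $H$, and
$\vol(H')\le(1+R)\vol(H)$. Suppose $H'=H$. Then $f$ maps each component of
$H$ into a component of $H$, up to homotopy. So some power of $f$
conjugates the fundamental group of some component into itself. The image
is a free factor of the same rank, hence is the whole group. This
contradicts full irreducibility. Thus $-\chi(H')>-\chi(H)$.

Now take $H=H_A\cup H_B$, which is large. If $-\chi(H)=1$ then $H_A=H_B$
has rank two, and both $A$ and $B$ are conjugate to its fundamental group.
So $-\chi(H)\ge2$. Since $-\chi(G)=k-1$, we reach $G$ from $H$ in at most
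$k-3$ of the above steps.
\end{proof}

\begin{conv}[Short circles]\label{shortconv}
Put $\epsilon=1/(8k)$. Let $G$ be admissible with $s(G)=1$. A circle in
$G$ is \emph{short} if its length is less than $\epsilon$. List the short
circles as $c_1,\dots,c_p$, with lengths $x_1\le\dots\le x_p$.
\end{conv}

\begin{lem}\label{short}
In this situation:
\begin{enumerate}
\item The distance between $c_i$ and $c_j$, $i\ne j$, is at least
$1-x_i-x_j$. In particular short circles are disjoint and $p\le k$.
\item For all $i$ we have $x_i\ge\epsilon R^{-p}$.
\item If $p=k$, then collapsing each $c_i$ to a point turns $G$ into a
tree, and $x_i\ge 2R^{i-k}/(R+4)$.
\end{enumerate}
\end{lem}

\begin{proof}
Two circles and a shortest path between them form a connected subgraph of
rank at least two. This gives (1).

Put $x_{p+1}=\epsilon$ and let $i\le p$. A map $f$ witnessing
admissibility cannot permute the unoriented free homotopy classes of
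$c_1,\dots,c_i$. So it sends one of them to a primitive class $\gamma$
outside this list. The reduced loop representing $\gamma$ has length at
most $Rx_i$. If this length is less than $\epsilon$, the image of the loop
has rank one, and so $\gamma$ is a short circle $c_j$ with $j>i$. In
either case $Rx_i\ge x_{i+1}$. This proves (2).

Let $p=k$. The collapsed graph has rank zero, so it is a tree, and the
$c_i$ are the only circles of $G$. Take $i=k$ above. Then $\gamma$ is not
a circle, so its image contains two circles. The loop travels from one of
them to the other and back. By (1) we get $Rx_k\ge2(1-2x_k)$. Together
with $Rx_i\ge x_{i+1}$ this proves (3).
\end{proof}

\begin{defn}
Let $\mathcal S(D)$ be the set of tight maps $g:\Gamma\to\Gamma'$ for
which $\Gamma'$ carries an admissible metric, $G'=(\Gamma',\ell)$, with
$\ell(g)\le D\,s(G')$.
\end{defn}

\begin{prop}\label{factor}
There are numbers $D_1=O(R^{k-5/2})$ and $D_2=R^{k-2}+O(R^{k-5/2})$ such
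that every fully irreducible $\phi$ with $\lambda(\phi)\le R$ is
represented by a composition $g_2g_1:\Gamma\to\Gamma'\to\Gamma$ with
$g_1\in\mathcal S(D_1)$ and $g_2\in\mathcal S(D_2)$.
\end{prop}

\begin{proof}
Put $\lambda=\lambda(\phi)$. We use a periodic fold line for $\phi$,
constructed as follows. Take a train track representative with an
eigenmetric, and view it as a map $G\to\lambda^{-1}G$ that is locally
isometric on edges. After subdividing, factor it into Stallings
folds~\cite{St}. Perform each fold continuously, passing to cores and
erasing vertices of valence two, and extend periodically. We obtain marked
metric graphs $G_t$, $t\in\mathbb R$, with $1$-Lipschitz maps
$G_t\to G_{t'}$ respecting markings for $t\le t'$. We also obtain
homotheties $G_{t+1}\to G_t$ of ratio $\lambda$ that represent $\phi$. In
particular each $G_t$ is admissible, and $s(G_t)=\lambda s(G_{t+1})$.

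On a bounded interval of $t$ there are finitely many marked graph types,
and edge lengths are piecewise linear, with a forest collapsing at each
change of type. So each function $\vol_{G_t}(A)$ is continuous, and only
finitely many conjugacy classes of free factors are represented by
subgraphs on that interval. Thus $s(G_t)$ is continuous.

We claim that for some $t$ two non-conjugate factors realize $s(G_t)$.
Otherwise $[0,1]$ is a finite disjoint union of closed sets of the form
$\{t:\vol_{G_t}(A)=s(G_t)\}$. Then a single class $[A]$ is the unique
minimizer on all of $[0,1]$. The homothety $G_1\to G_0$ shows that $\phi$
fixes $[A]$, a contradiction.

Shift the parameter and rescale so that there are two minimizers at $t=0$,
hence also at $t=1$, and so that $s(G_0)=\lambda$ and $s(G_1)=1$. Write
$E=(1+R)^{k-3}$. By Lemma~\ref{two},
$$
\vol(G_0)\le2\lambda E,\qquad \vol(G_1)\le 2E.
$$
Choose $t\in(0,1)$ with $s(G_t)=\sqrt\lambda$, and a factor $B$ realizing
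this value. One of the two minimizers at time $0$, say $A$, is not
conjugate to $B$. Since $\vol_{G_t}(A)\le\vol_{G_0}(A)=\lambda$,
Lemma~\ref{two} gives
$$
\vol(G_t)\le(\lambda+\sqrt\lambda)E.
$$
Replace $G_0\to G_t$ and $G_t\to G_1$ by tight maps $g_1$ and $g_2$ using
Lemma~\ref{basic}(2). Then
$$
\frac{\ell(g_1)}{s(G_t)}\le(6k+2)\sqrt R\,E,\qquad
\frac{\ell(g_2)}{s(G_1)}\le(R+\sqrt R+6k)E.
$$
Take the right-hand sides as $D_1$ and $D_2$, and identify the underlying
graphs of $G_1$ and $G_0$ by the homothety.
\end{proof}

\section{Reduced paths}

\begin{prop}\label{paths}
Let $G$ be admissible with $s(G)=1$, and let $0\le D\le R^k$. The number
of reduced edge paths in $G$ of length at most $D$ is at most
$$
\exp\big(hD+O(DR^{-1/2}+\log R)\big).
$$
\end{prop}

\begin{proof}
We use Convention~\ref{shortconv}. Give a path $\gamma$ the \emph{weight}
$e^{-h\ell(\gamma)}$. It suffices to bound the total weight of the paths
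in question by $\exp O(DR^{-1/2}+\log R)$.

Call a reduced path \emph{plain} if no subpath goes once around a short
circle. By Lemma~\ref{basic}(3) there are $e^{O(t+1)}$ plain paths of
length at most $t$. Since $h$ is large, summing a geometric series gives
\begin{equation}\label{plain}
\sum_{\gamma\text{ plain},\ \ell(\gamma)\ge t}e^{-h\ell(\gamma)}=O(e^{-ht})
\qquad\text{for }0\le t\le1.
\end{equation}

A \emph{spiral} of a reduced path is a maximal subpath that lies in a
short circle and goes at least once around it. The pieces before, between
and after the spirals are plain. A spiral in $c_i$ with given endpoints is
determined by its direction and its number $n\ge1$ of full turns. So the
total weight of such spirals is at most
$$
2\sum_{n\ge1}e^{-hnx_i}\le\sigma_i:=\frac2{hx_i}.
$$

An \emph{$(i,j)$-connector} is a nontrivial plain path from $c_i$ to $c_j$
whose first edge is not in $c_i$ and whose last edge is not in $c_j$. The
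piece between two consecutive spirals is a connector. The union of an
$(i,j)$-connector with $c_i$ and $c_j$ is a connected core subgraph that
strictly contains $c_i$, even when $i=j$. It therefore has volume at least
$1$, and the connector has length at least $1-2\epsilon$. Hence a path of
length at most $D$ has at most $2D+1$ spirals.

Let $J_{ij}$ be the total weight of the $(i,j)$-connectors, and let $K$ be
the symmetric matrix with entries $K_{ij}=\sqrt{\sigma_i\sigma_j}\,J_{ij}$.
By \eqref{plain}, paths without spirals have total weight $O(1)$. Paths
with $n\ge1$ spirals have total weight at most
$$
O(1)\sum_{i_1,\dots,i_n}\sigma_{i_1}J_{i_1i_2}\sigma_{i_2}\cdots
J_{i_{n-1}i_n}\sigma_{i_n}\le O(1)\,\|K\|^{n-1}\sum_i\sigma_i,
$$
where $\|K\|$ is the Euclidean operator norm. By Lemma~\ref{short}(2) we
have $\sum_i\sigma_i=O(R^k)$. It remains to prove that
\begin{equation}\label{norm}
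\|K\|\le1+O(R^{-1/2}).
\end{equation}
Note that $e^h\le R^k$, so that $e^{2\epsilon h}\le R^{1/4}$.

Suppose first that $p<k$. Then $\sigma_i=O(R^{k-1})$ by
Lemma~\ref{short}(2). By \eqref{plain},
$$
J_{ij}=O(e^{-h(1-2\epsilon)})=O(hR^{3/4-k}).
$$
Thus $K_{ij}=O(hR^{-1/4})$, and \eqref{norm} holds.

Now suppose that $p=k$. A connector projects to a nontrivial path in the
tree of Lemma~\ref{short}(3). This path is reduced, because a backtrack
would require a full turn around a short circle. Hence $J_{ii}=0$. Let
$i\ne j$. If the arc from $c_i$ to $c_j$ in the tree meets no third
circle, there is exactly one $(i,j)$-connector, and its length is at least
$1-x_i-x_j$. Otherwise there are at most $2^k$ connectors, since each
intermediate circle can be passed in at most two ways. By
Lemma~\ref{short}(1), each then has length at least
$(1-x_i-x_j)+(1-2\epsilon)$. As $2^ke^{-h(1-2\epsilon)}\le1$, in both
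cases $J_{ij}\le e^{-h(1-x_i-x_j)}$. Therefore
$$
K_{ij}\le\frac{\sqrt{w(x_i)w(x_j)}}{he^h},\qquad\text{where }
w(x)=\frac{2e^{2hx}}x.
$$
The function $w$ is convex, and $x_i$ lies in the interval
$[2R^{i-k}/(R+4),\epsilon]$. At the left endpoint $w$ equals
$R^{k+1-i}(1+O(h/R))$. At the right endpoint it is $O(R^{1/4})$, which is
smaller. Since $he^h=R^{k-1/2}$, we conclude that
$$
K_{ij}\le R^{(3-i-j)/2}\big(1+O(h/R)\big)\qquad\text{for }i\ne j.
$$
So $K_{12}=K_{21}\le1+O(h/R)$, and all other entries are $O(R^{-1/2})$.
This proves \eqref{norm}.
\end{proof}

The metric in the definition of $\mathcal S(D)$ varies with the map.
Clusters allow one metric to serve for many maps at once.

\begin{cor}\label{count}
For $0\le D\le R^k$ we have
$$
\#\mathcal S(D)\le\exp\big(hD+O(DR^{-1/2}+\log R)\big).
$$
\end{cor}

\begin{proof}
Let $g\in\mathcal S(D)$, and scale its metric so that $s(G')=1$. All
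circles of $G'$ have length at least $\epsilon R^{-k}$. By
Lemma~\ref{basic}(3) the entries of $M(g)$ are $R^{O(1)}$. So
$\mathcal S(D)$ meets only $R^{O(1)}$ clusters.

In each such cluster fix one $g\in\mathcal S(D)$ and its metric $\ell$. By
Lemma~\ref{basic}(1), every map in the cluster sends each edge $e$ to a
reduced path of length $D_e=\ell(g(e))$, and $\sum_eD_e\le D$. Apply
Proposition~\ref{paths} to each of the at most $3k-3$ edges and multiply.
\end{proof}

\section{Conjugate train track maps}

For the lower bound we need to know that different train track maps are
seldom conjugate.

\begin{prop}\label{few}
Let $\phi$ be fully irreducible with $\lambda=\lambda(\phi)\le R$. Let
$\mathcal F$ be a set of pairwise non-homotopic train track maps
$\Gamma\to\Gamma$. Suppose that each has connected Whitehead graphs and
represents $\phi$ for some marking of $\Gamma$. Then
$\#\mathcal F\le R^{O(1)}$.
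\end{prop}

\begin{proof}
Fix $f\in\mathcal F$, and call a subpath of any $f^j(e)$ a \emph{leaf
path}. We first show that there are at most $n^2R^{O(1)}$ leaf paths with
at most $n$ edges. Choose $j$ minimal with $\lambda^j\ge nR^{3k}$. By
\eqref{ratio}, every $f^j(e)$ has between $n$ and $nR^{6k+1}$ edges. Since
$M(f)$ is irreducible, a leaf path occurs in some $f^i(e)$ with $i\ge j$.
If it has at most $n$ edges, it therefore lies in the $f^j$-image of a
path with at most two edges. The bound follows.

Now let $f'\in\mathcal F$. Let $G$ and $G'$ be copies of $\Gamma$, marked
so that $f$ and $f'$ respectively represent $\phi$. Give them eigenmetrics
and maps $\pi,\pi'$ to $T$ as in Proposition~\ref{tree}. Let $d$ be the
length of a shortest edge of $G'$. By Proposition~\ref{tree}(3) we may
assume that
$$
\frac d{4R}\le\vol(G)\le\frac d4.
$$
The change of marking $G'\to G$ is a homotopy equivalence
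$u:\Gamma\to\Gamma$ with $uf'\simeq fu$. So the homotopy class of $u$
determines $f'$, and it suffices to show that there are $R^{O(1)}$
possibilities for $u$.

For each unoriented edge $e$ of $\widetilde G'$ choose, equivariantly, a
leaf $l_e$ through $e$. Let $m_e$ be the point on the realization of $l_e$
in $\widetilde G$ for which $\pi(m_e)$ is the midpoint of $\pi'(e)$. We
claim that every leaf $l$ through $e$ passes through $m_e$ when realized
in $\widetilde G$.

Let $y^-,y^+\in l_e$ and $z^-,z^+\in l$ be the points of $\widetilde G$
that map to the endpoints of $\pi'(e)$, with $\pi(y^\pm)=\pi(z^\pm)$. By
Proposition~\ref{tree}(4), the set $\pi([y^\pm,z^\pm])$ lies within $d/4$
of $\pi(y^\pm)$. But $\pi(m_e)$ is at distance at least $d/2$ from that
point. So $m_e$ lies on neither $[y^-,z^-]$ nor $[y^+,z^+]$. Since
$$
m_e\in[y^-,y^+]\subseteq[y^-,z^-]\cup[z^-,z^+]\cup[z^+,y^+],
$$
the claim follows.

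If $m_e$ is interior to an edge of $\widetilde G$, move it equivariantly
to an endpoint of that edge. The claim remains true.

Let $\widetilde Y$ be the graph with a vertex for each edge of
$\widetilde G'$, in which $e$ and $e'$ are joined when they are
consecutive in some leaf. It is connected because the Whitehead graphs of
$f'$ are connected. The quotient $Y=\widetilde Y/F$ has $O(1)$ edges. It
has a natural map $\iota:Y\to\Gamma$, sending vertices to midpoints of
edges, and $\iota$ is surjective on fundamental groups. The pair
$(Y,\iota)$ is determined by the Whitehead graphs of $f'$, so there are
$O(1)$ possibilities for it.

Send the vertex $e$ of $\widetilde Y$ to $m_e$, and the edge from $e$ to
$e'$ to $[m_e,m_{e'}]$. This equivariant map descends to a map
$\beta:Y\to\Gamma$ with $\beta\simeq u\iota$. So $\beta$ and $\iota$
determine $u$ up to homotopy. By the claim, each $[m_e,m_{e'}]$ lies in a
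leaf, and its length is at most $\vol(G')+2\vol(G)$. By \eqref{ratio} and
our choice of $\vol(G)$, it has $R^{O(1)}$ edges. Thus $\beta$ is given by
$O(1)$ leaf paths with $R^{O(1)}$ edges each. By the first paragraph there
are $R^{O(1)}$ possibilities.
\end{proof}

\section{Proof of the main result}

\begin{prop}[A large cluster]\label{large}
There is a cluster containing at least
$$
\exp\big(hR^{k-2}-O(R^{k-3}\log R)\big)
$$
pairwise non-homotopic train track maps. They have connected Whitehead
graphs and represent fully irreducible elements with stretch factor at
most $R$.
\end{prop}

\begin{proof}
Let $\Gamma$ have vertices $v_1,\dots,v_k$, a loop $a_i$ at each $v_i$,
and an edge $e_i$ from $v_i$ to $v_{i+1}$ for $i<k$. Put
$$
\alpha=\frac2{R^k-R-1},\quad
m=\Big\lfloor\frac{h(R^{k-2}-3R^{k-3})}{2h+2}\Big\rfloor,\quad
P=\Big\lfloor\frac m{h\alpha}\Big\rfloor,\quad
Q=\Big\lfloor\frac m{h\alpha R}\Big\rfloor.
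$$
Choose nonzero integers $p_1,q_1,\dots,p_m,q_m$ with $\sum|p_j|=P$ and
$\sum|q_j|=Q$. Consider the path
$$
\omega=(\bar e_{k-1}a_{k-1}\bar e_{k-2}\cdots a_3\bar e_2)\,
\Big(\prod_{j=1}^m a_2^{p_j}e_2a_3^{q_j}\bar e_2\Big)\,\bar a_2
$$
from $v_k$ to $v_2$. For $k=3$ the first bracket is just $\bar e_2$.
Define $f:\Gamma\to\Gamma$ by
\begin{align*}
f(a_i)&=a_{i+1}\quad(i<k), & f(a_k)&=\bar e_1a_1e_1a_2,\\
f(e_i)&=e_{i+1}\quad(i<k-1), & f(e_{k-1})&=\omega.
\end{align*}
Thus $f(v_i)=v_{i+1}$ for $i<k$, and $f(v_k)=v_2$. The matrix $M(f)$
depends only on $m,P,Q$, so all these maps lie in one cluster.

\emph{Homotopy classes.} The map $f$ sends the subgraph spanned by
$v_1,\dots,v_{k-1}$ isomorphically onto the subgraph $\Gamma_+$ spanned by
$v_2,\dots,v_k$. It sends the remaining generator $e_{k-1}a_k\bar e_{k-1}$
to $\omega(\bar e_1a_1e_1)a_2\bar\omega$, and $\omega$ lies in $\Gamma_+$.
So $f$ is surjective on fundamental groups, hence is a homotopy
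equivalence. The loop $a_{k-1}e_{k-1}a_k\bar e_{k-1}$ maps to the
cyclically reduced loop $a_k\omega\bar e_1a_1e_1a_2\bar\omega$. This loop
crosses $a_1$ exactly once, so it determines $\omega$. Different choices
therefore give non-homotopic maps.

\emph{The train track property.} Call a turn \emph{bad} if its two
directions coincide or if it is $\{\bar e_{i-1},e_i\}$ for some $i$. No
path $f(e)$ crosses a bad turn. At $v_1,\dots,v_{k-2}$ the map on
directions shifts indices. At $v_{k-1}$ it sends $a_{k-1},\bar a_{k-1}$ to
$a_k,\bar a_k$, and it sends both $\bar e_{k-2}$ and $e_{k-1}$ to
$\bar e_{k-1}$. At $v_k$ it sends $a_k,\bar a_k,\bar e_{k-1}$ to
$\bar e_1,\bar a_2,a_2$. So only bad turns map to bad turns, and every
$f^j(e)$ is reduced.

Each edge in the cyclic list $a_2,\dots,a_k,e_1,\dots,e_{k-1}$ is crossed
by the image of its predecessor. Also $f(a_k)$ crosses $a_1$, and
$f(a_1)=a_2$. Hence $M(f)$ is irreducible.

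\emph{Whitehead graphs.} The path $f(a_k)$ crosses the turns
$\{e_1,a_1\}$, $\{e_1,\bar a_1\}$ and $\{\bar e_1,a_2\}$. Their iterated
images include $\{e_i,a_i\}$, $\{e_i,\bar a_i\}$ and
$\{\bar e_i,a_{i+1}\}$ for all $i<k$, as well as
$\{\bar e_{k-1},\bar a_k\}$. These turns connect all Whitehead graphs.

\emph{Full irreducibility.} On homology $f$ acts by the matrix $B$ with
$a_i\mapsto a_{i+1}$ for $i<k$ and $a_k\mapsto a_1+a_2$. Its
characteristic polynomial $x^k-x-1$ is irreducible over $\mathbb Q$ by a
theorem of Selmer~\cite{Se}. The directed graph of $B$ is strongly
connected and has cycles of lengths $k$ and $k-1$. So $B$ is primitive,
and one eigenvalue $\theta$ strictly dominates the others in modulus. For
$j\ge1$ the characteristic polynomial of $B^j$ is a power of the minimal
polynomial of $\theta^j$. It has $\theta^j$ as a simple root, so it is
irreducible. Hence $B^j$ preserves no proper nonzero rational subspace,
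and $f$ represents a fully irreducible element.

\emph{The stretch factor.} Put $\ell(e_i)=R^{i-2}$ and
$\ell(a_i)=\alpha R^{i-2}$. Then $\ell(f(e))=R\ell(e)$ for every edge
$e\ne e_{k-1}$. For $e=a_k$ this is the definition of $\alpha$. Moreover
\begin{align*}
\ell(\omega)&=(1+\alpha)(1+R+\dots+R^{k-3})+2m+\alpha P+\alpha RQ\\
&\le3R^{k-3}+2m+\frac{2m}h\le R^{k-2}=R\ell(e_{k-1}).
\end{align*}
So the Perron--Frobenius eigenvalue of $M(f)$ is at most $R$.

\emph{The count.} The number of choices is
$Z=4^m\binom{P-1}{m-1}\binom{Q-1}{m-1}$. Both $m^2/P$ and $m^2/Q$ are
$O(h/R)$. Stirling's formula therefore gives
$$
\log Z=m\Big(2+\log\frac{4}{h^2\alpha^2R}\Big)+O(\log R).
$$
We have $4/(\alpha^2R)=R^{2k-1}(1+O(R^{1-k}))$ and $R^{2k-1}=h^2e^{2h}$.
Hence
$$
\log Z=m(2+2h)+O(\log R)=hR^{k-2}+O(R^{k-3}\log R),
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The maps of Proposition~\ref{large} have the same frequency matrix, hence
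the same stretch factor $\lambda\le R$. By Proposition~\ref{few}, at most
$R^{O(1)}$ of them represent any one conjugacy class. This proves part (2)
and the lower bound in part (1).

A homotopy equivalence $\Gamma\to\Gamma$ determines a single conjugacy
class in $Out(F)$. So Proposition~\ref{factor} gives
$N_k(R)\le\#\mathcal S(D_1)\cdot\#\mathcal S(D_2)$. Since
$D_1+D_2=R^{k-2}+O(R^{k-5/2})$, Corollary~\ref{count} yields
$$
\log N_k(R)\le hR^{k-2}+O(R^{k-5/2}\log R).
$$
This is the upper bound in part (1).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{B} and~\ref{C}]
For $R=e^L$ we have $h+\log h=(k-\frac12)L$. Hence
$h=(k-\frac12)L-\log\big((k-\frac12)L\big)+o(1)$, and Corollary~\ref{B}
follows from Theorem~\ref{A}.

Let $0<\eta\le1$. By Lemma~\ref{basic}(2) and (3), an $(R,\eta)$-thick
element is represented by a tight map whose edge images contain
$O(R/\eta)$ edges in total. There are $\exp O(R/\eta)$ such maps. For
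$\eta=\delta R^{3-k}$ this bound is $\exp O(R^{k-2}/\delta)$. It is
$o(N_k(R))$ by Theorem~\ref{A}, since $h\to\infty$.
\end{proof}

\end{document}
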